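\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.08in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theor}{Theorem}[section]
\newtheorem{prop}[theor]{Proposition}
\newtheorem{cor}[theor]{Corollary}
\newtheorem{lemma}[theor]{Lemma}
\newtheorem{conj}[theor]{Conjecture}
\newtheorem*{maintheor}{Main theorem}
\theoremstyle{definition}
\newtheorem{defin}[theor]{Definition}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\PP}{\mathbb P}
\newcommand{\HH}{\mathbb H}
\newcommand{\Lef}{\mathbb L}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cM}{\mathcal M}
\newcommand{\cH}{\mathcal H}
\newcommand{\fa}{\mathfrak a}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Supp}{Supp}
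\DeclareMathOperator{\lct}{lct}

\title[The monodromy conjecture for high-order poles of ideals]{The monodromy conjecture for high-order poles of ideals, and exactness of residue forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the strong local monodromy conjecture, with multiplicities, for poles of order at least $n-2$ of the motivic zeta function of any ideal, and of any tuple of ideals, in $n$ variables. For $n\le3$ this settles the conjecture for ideals and the multivariable conjecture. It also gives the classical conjecture, for poles of every order, for polynomials that are linear forms in all but three of their variables. The proof passes through a statement about volume forms on singular varieties.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $n\ge2$, and let $\fa_1,\ldots,\fa_r\subset\C[x_1,\ldots,x_n]$ be nonzero ideals vanishing at $0$. They define two objects in the variables $s_1,\ldots,s_r$ (see Subsection~\ref{ss:precise}):

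-- the local motivic zeta function \cite{DL}, with its Hodge and topological specializations, whose poles are hyperplanes;

-- the local Bernstein--Sato ideal $\mathcal B\subset\C[s_1,\ldots,s_r]$, which for $r=1$ is generated by the polynomial $b_{\fa,0}$ of Budur, Musta\c t\u a and Saito \cite{BMS}.

\begin{conj}[The strong monodromy conjecture with multiplicities]\label{conj}
If a hyperplane $\ell=0$ is a pole of order $k$, then $\ell^k$ divides every element of $\mathcal B$.
\end{conj}

For one polynomial this is the strongest form of the conjecture of Igusa, Denef and Loeser. For several polynomials it refines Budur's multivariable conjecture \cite{Bu}. The closest earlier results are these.

\vspace{1ex}

i) For one polynomial, poles of order $n$ are Bernstein--Sato roots by Nicaise--Xu \cite{NX}; see \cite{MTV} for the multiplicity at an isolated singularity. Esterov \cite{Es} proved that poles of order $n-1$ are roots. Budur--Shi--Zuo \cite{BSZ} obtained a root from each boundary divisor of the log canonical modification.

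\vspace{1ex}

ii) For $n=2$, see Loeser \cite{Lo} for one polynomial and Tan \cite{Ta} for several. For ideals, Van Proeyen--Veys \cite{VV} proved the weaker eigenvalue form.

\vspace{1ex}

iii) Special families include monomial ideals \cite{HMY}, hyperplane arrangements \cite{DY}, and a class of homogeneous polynomials in three variables \cite{BV}.

\begin{theor}\label{mainth}
Conjecture~\ref{conj} holds for all poles of order at least $n-2$, for every tuple of ideals. In particular, it holds in full for $n\le3$.
\end{theor}

This extends the root statement of \cite{Es} from a polynomial to tuples of ideals, lowers the order by one, and adds multiplicities. The passage to ideals also reaches poles of arbitrarily low order, compared with the number of variables, in the classical conjecture.

\begin{cor}\label{cor:linear}
Let $G=\sum_l y_lf_l(x_1,\ldots,x_d)\ne0$, with any number of variables $y_l$. A pole $-q$ of order $k$ of the zeta function of $G$ at $0$ is a root of $b_{G,0}$ of multiplicity at least $k$, provided that $k\ge d-2$ if $q\neq1$, and $k\ge d-1$ if $q=1$. For $d\le3$ the conclusion holds for all poles.
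\end{cor}

For general ideals and polynomials, we do not settle the orders below $n-2$. Nor do we extend the explicit compact eigencycles of \cite{Es}: our argument uses relative cohomology.

\subsection{The idea of the proof}

1. On a chart of their common blow-up the ideals become principal, and the Bernstein identity persists. The chart is singular, so we work with a volume form on the smooth complement of a hypersurface in an arbitrary variety.

2. Suppose that the candidate pole has multiplicity $m$ in the Bernstein identity. Artin vanishing and the weights of nearby cycles show that the residue forms on equal-ratio strata of codimension greater than $m$ are exact, under suitable boundary conditions.

3. We follow these strata through a minimal model program. Points are excluded, and curves contribute nothing in order $n-1$. On the last model of a surface, exactness gives either a simple ruling or a vector field rescaling the residue form. Both force its contribution to vanish.

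4. The contribution of a surface can change along the program. Each change not already accounted for by the curves produces a sphere with a nonzero period, contradicting step~2.

\subsection{The role of AI and of earlier ideas}

This text was written by an AI model. Following equal-ratio strata through the minimal model program is the method of \cite{NX,Es}. Roots are detected by nonexact residues in \cite{Lo,Es}. Cohomology with mixed boundary conditions is combined with positivity on the log canonical model in \cite{BSZ}; for $m=0$, Proposition~\ref{prop:exact} is close in spirit to that work. Weights are related to multiplicities of roots in \cite{Sa2}. The surface invariant $R$ and its blow-up rule are due to Veys \cite{Ve}.

\subsection{Precise form of the results}\label{ss:precise}

Choose nonzero generators $f_{jl}$ of $\fa_j$. Put
$$\delta=\prod_{j,l}\delta(t_{jl}-f_{jl}),\qquad s_j=-\sum_l\partial_{t_{jl}}t_{jl},\qquad \mathfrak t_j=(t_{jl})_l.$$
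Let $\mathcal V$ be the ring generated by the germs at $0$ of algebraic differential operators in $x$, the $t_{jl}$, and the $t_{jl}\partial_{t_{jl'}}$. Then $\mathcal B$ consists of the polynomials $b$ with
\begin{equation}\label{eq:BS}
b(s_1,\ldots,s_r)\,\delta\in\mathcal V\,\mathfrak t_1\cdots\mathfrak t_r\,\delta .
\end{equation}
For $r=1$, and for principal ideals, this is the usual definition.

Let $\rho$ be a projective log resolution of $\prod\fa_j$ which is an isomorphism off its zero set. Let $E_i$ be the components of the total transform, $N_{ij}=\ord_{E_i}\fa_j$, and $\nu_i=1+\ord_{E_i}dx$. With $E_I^\circ$ the open strata and $T_j=\Lef^{-s_j}$, the zeta function is
$$
Z=\sum_{I\ne\varnothing}[E_I^\circ\cap\rho^{-1}(0)]\prod_{i\in I}\frac{\Lef-1}{\Lef^{\nu_i}\prod_jT_j^{-N_{ij}}-1}.
$$
Let $\mathcal R$ be obtained from $K_0(\mathrm{Var}_\C)\otimes\Q$ by adjoining the rational powers of $\Lef$ and inverting $\Lef^a-1$ for $a\neq0$. For $q\in\Q^r$, the substitution $T_j=\Lef^{q_j}e^{-(\Lef-1)u}$ turns $Z$ into an element of $\mathcal R((u))$. Its pole order is the \emph{order at $-q$}. For $r=1$ this is the Rodrigues--Veys order \cite{RV} used in \cite{Es}.

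A hyperplane is a \emph{pole of order at least $k\ge1$} if its rational points of order at least $k$ are dense among its real points. The same definition applies to the Hodge zeta function, and to the topological one with $s_j=-q_j+u$. For these it gives the ordinary pole order.

\begin{maintheor}[Detailed form of Theorem~\ref{mainth}]
Suppose that some $b\in\mathcal B$ vanishes to order exactly $m\ge0$ along a hyperplane. Then the motivic, Hodge and topological zeta functions have pole order at most $\max(m,n-3)$ along it.
\end{maintheor}

\subsection{The structure of the paper}

Section~\ref{s:setting} states the theorem for volume forms. Section~\ref{s:exact} proves exactness of residues, and Section~\ref{s:mmp} treats points and curves. Section~\ref{s:coef} computes the coefficient of order $n-2$, and Sections~\ref{s:lines} and~\ref{s:vanish} prove that it vanishes. Section~\ref{s:ideals} returns to ideals.

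\section{Volume forms, null strata, and residues}\label{s:setting}

\subsection{The theorem for volume forms}

Let $X$ be a smooth affine variety and $f\in\cO(X)$. Let $U$ be a smooth irreducible closed subvariety of $X\setminus f^{-1}(0)$, of dimension $n\geq 2$. Its closure may have any singularities. Let $\Omega$ be a root of a nowhere vanishing pluricanonical form on $U$. We view it as an $n$-form with coefficients in a rank one local system $L$ of finite order.

A \emph{resolution} is a projective morphism $h:Y\to X$ from a smooth variety, which identifies the dense open set $\{f\circ h\ne0\}$ with $U$, and for which $Y\setminus U=\bigcup E_i$ has simple normal crossings (SNC). Put $N_i=\ord_{E_i}f$ and $\alpha_i=1+\ord_{E_i}\Omega$. For a locally closed set $\Pi\subset f^{-1}(0)$, put
$$
Z_\Pi=\sum_{I\ne\varnothing}[E_I^\circ\cap h^{-1}(\Pi)]\prod_{i\in I}\Phi_i,\qquad
\Phi_i=\frac{\Lef-1}{\Lef^{\alpha_i}e^{(\Lef-1)N_iu}-1}.
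$$

All $\mathcal D$-modules are right modules. Let $\Lambda=\C[\eps]_{(\eps)}$. We assume throughout that, in the direct image to $X$ of $\cO_U\Omega\otimes\Lambda f^\eps$,
\begin{equation}\label{eq:Bm}
\eps^m\,\Omega f^\eps\in\Omega f^{\eps+1}\cdot(\mathcal D_X\otimes\Lambda).
\end{equation}

\begin{theor}\label{thm:core}
The pole order of $Z_\Pi$ at $u=0$ is at most $\max(m,n-2)$. It is at most $\max(m,n-3)$ in each of the following cases.
\begin{enumerate}
\item[(a)] $m=0$.
\item[(b)] $\alpha_i+N_i>0$ for all $i$. (This does not depend on the resolution.)
\item[(c)] A morphism from $X$ to a neighborhood $B$ of $0\in\A^n$ sends $\Pi$ to $0$ and identifies $U$ with $B\setminus\{p_1\cdots p_e=0\}$, where the $p_a$ are coprime irreducible polynomials vanishing at $0$. Up to a root of a unit on $B$, we have $\Omega=dx/\prod p_a^{c_a}$ with all $c_a>1$. If $e=1$, then moreover $c_1\ge1+\lct_0(p_1)$.
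\end{enumerate}
\end{theor}

For $\alpha\ne0$ put $\phi(\alpha)=(\Lef-1)/(\Lef^\alpha-1)$ and $\theta(\alpha)=\Lef^\alpha\phi(\alpha)^2$. Then
\begin{equation}\label{eq:expand}
\Phi_i=\frac{1+O(u)}{N_iu}\quad(\alpha_i=0),\qquad
\Phi_i=\phi(\alpha_i)-N_i\theta(\alpha_i)u+O(u^2)\quad(\alpha_i\ne0),
\end{equation}
\begin{equation}\label{eq:ident}
\Lef-1+\phi(b)+\phi(-b)=0,\qquad\theta(-b)=\theta(b),\qquad\phi(1)=1,\qquad\theta(1)=\Lef.
\end{equation}
The proof applies word for word to the topological zeta function, with Euler characteristics, $\Lef=1$, $\Phi_i=1/(\alpha_i+N_iu)$ and $\phi(\alpha)=1/\alpha$. The Hodge case follows by specialization.

\subsection{Residues}

A \emph{null stratum of depth $k$} is a component $W$ of an intersection of $k\ge1$ divisors $E_i$ with $\alpha_i=0$. For $\Omega=f^{-q}dx$ these are the equal-ratio strata of \cite{Es}. We call $W$ \emph{vertical} if $h(W)$ is a point.

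The iterated residue $\omega_W$ of $\Omega$ is a volume form on the open stratum $W^\circ$, with coefficients in a local system $L_W$. The \emph{defect} of a prime divisor on a model of $W$ is one plus the order of $\omega_W$ along it. On $W\cap E_j$ it equals $\alpha_j$. Divisors are called \emph{positive}, \emph{negative} or \emph{null} according to their defect, and \emph{neutral} if it is $1$.

Given a set of positive components of $W\setminus W^\circ$, extend $L_W$ by $Rj_*$ across the other components and then by zero across the given ones. The result is computed by the meromorphic forms that are logarithmic of positive order along the given components (see \cite{EV}). So $\omega_W$ defines a class in its hypercohomology.

\section{Exactness of residue forms}\label{s:exact}

\begin{prop}\label{prop:exact}
Let $M=\sum\mu_iE_i$ be a semiample $\Q$-divisor on a resolution, whose positive and negative parts have disjoint supports $M_+$ and $M_-$. Assume that
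$$\mu_i>0\ \Rightarrow\ \alpha_i>0,\qquad\qquad\mu_i=0\ \Rightarrow\ \alpha_i+N_i>0 .$$
Let $W\not\subset\Supp M$ be a null stratum of depth $k>m$. Let $P$ be the extension of $L_W$ by zero across $M_+$ and by $Rj_*$ elsewhere. Then:
\begin{enumerate}
\item for every $x\in X$, the class of $\omega_W$ in $\HH^{\dim W}(W\cap h^{-1}(x),P)$ is zero;
\item on a general fiber $F$ of $W\to h(W)$, the volume form induced by $\omega_W$ has zero class in $\HH^{\dim F}(F,P)$. In particular $\dim F>0$.
\end{enumerate}
If $m=0$, the conclusions hold for $M=0$ with no assumption on the $\alpha_i$.
\end{prop}

\begin{proof}
\emph{A left exact functor.} Choose generating sections $\sigma_0,\ldots,\sigma_N$ of a multiple of $M$ and regard them as rational functions. Their norm tends to infinity near $M_+$. Hence
$$\tau=(h,\sigma):Y\setminus M_+\to X\times\A^{N+1}$$
is proper, and $\tau^{-1}(X\times0)=M_-$. Put $Y'=Y\setminus\Supp M$ and $X'=X\times(\A^{N+1}\setminus0)$. For a regular holonomic module $\mathcal F$ on $Y'$, let $\mathcal F^\natural$ be its $!$-extension across $M_+$ and $*$-extension across $M_-$. Then
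$$h_+\mathcal F^\natural=\mathsf G\tau_+\mathcal F,\qquad \mathsf G=\mathrm{pr}_!\,j_*,$$
where $j:X'\to X\times\A^{N+1}$ is the inclusion and $\mathrm{pr}$ is the projection to $X$. The functor $j_*$ is left $t$-exact. So is $\mathrm{pr}_!$, since $\mathrm{pr}$ is affine \cite[4.1.2]{BBD}. Thus $\mathsf G$ is left $t$-exact. Note that $\tau$ embeds $U$ as a closed subvariety of $X'\setminus\{f=0\}$.

\smallskip\noindent\emph{Lattices.} Let $\cM$ be the $*$-extension of $\cO_U\Omega\otimes\Lambda f^\eps$ to $Y$. For a set $S$ of indices $i$ with $\alpha_i\in\Z$, define the submodule
$$
\cM_S=\sum_{K\subset S}\eps^{|K|}\Lambda\cdot\{\eta f^\eps:\ \ord_{E_i}\eta\ge0\text{ for }i\in S\setminus K\}.
$$
In adapted coordinates this is an external product of modules in one variable. For $i\in S$ the factor is spanned by $y^{a+N_i\eps}dy$ for $a\ge0$ and $\eps y^{a+N_i\eps}dy$ for $a<0$. It follows that $\eps^n\cM\subset\cM_S$, and that $\cM_S/\eps$ is the $!$-extension of $L$ along $S$ and its $*$-extension elsewhere. For $\alpha_i\notin\Z$ the two extensions coincide.

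Let $\cM_+$ and $\cM_{\ge0}$ correspond to the indices with $\mu_i>0$ and with $\mu_i\ge0$. By assumption, $\Omega f^\eps$ is a section of $\cM_+$ and $\Omega f^{\eps+1}$ is a section of $\cM_{\ge0}$. By Beilinson's construction \cite{Be},
$$\cM_+/\cM_{\ge0}=\Psi^\natural,$$
where $\Psi$ is the module of unipotent nearby cycles of $L$ on $Y'$. On it, $\eps$ acts as a nonzero multiple of the logarithm of monodromy.

The immersion $U\to X'$ is affine, so $\tau_+((\cM_+/\eps)|_{Y'})$ is a single module. Left exactness gives $\cH^{-1}h_+(\cM_+/\eps)=0$, so $\cH^0h_+\cM_+$ has no $\eps$-torsion. The kernel of $\cH^0h_+\cM_+\to\cH^0h_+\cM$ is killed by $\eps^n$, hence is zero. Therefore \eqref{eq:Bm} holds already in $\cH^0h_+\cM_+$. Consequently $\eps^m$ kills the class
$$[\Omega f^\eps]\in\cH^0h_+\Psi^\natural=\cH^0\mathsf G\Psi',\qquad\Psi'=\tau_+\Psi .$$

\smallskip\noindent\emph{Weights.} We use mixed Hodge modules \cite{Sa1}, adding to $L$ its Galois conjugates. Since $\tau$ is proper, $\Psi'$ is the module of unipotent nearby cycles on $X'$ of a pure module of weight $n$. Its weight filtration $\mathsf W$ is thus the monodromy filtration centered at $n-1$, and $\ker\eps^m\subset\mathsf W_{n+m-2}\Psi'$. By left exactness, $[\Omega f^\eps]$ comes from $\cH^0\mathsf G(\mathsf W_{n+m-2}\Psi')$.

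Near $W^\circ$, the largest quotient of $\Psi$ supported on $W^\circ$ is $L_W[n-k](1-k)$, and the quotient map is the iterated residue. By adjunction we obtain a morphism $\Psi\to\mathcal N$, where $\mathcal N$ is the $*$-extension of this quotient to $Y'$. Both $\mathcal N$ and $\tau_+\mathcal N$ have weights at least
$$n-k+2(k-1)>n+m-2.$$
In the derived category of mixed Hodge modules, any morphism from weights $\le w$ to weights $>w$ vanishes \cite[\S4.5]{Sa1}. Hence $\mathsf W_{n+m-2}\Psi'\to\tau_+\mathcal N$ is zero, and
\begin{equation}\label{eq:zero}
[\omega_W]=0\quad\text{in }\cH^0h_+\mathcal N^\natural .
\end{equation}
If $m=0$ and $M=0$, this is immediate from \eqref{eq:Bm}, since the residue map $\cM\to\mathcal N$ kills $\Omega f^{\eps+1}$.

The de Rham complex of $\mathcal N^\natural$ is $P[\dim W]$. Applying the de Rham functor to \eqref{eq:zero} and taking stalks gives (1). Over a dense open subset of $h(W)$, the module in \eqref{eq:zero} is the direct image of the Gauss--Manin connection with fibers $\HH^{\dim F}(F,P)$. This gives (2).
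\end{proof}

\section{Null strata in the minimal model program}\label{s:mmp}

\subsection{The sequence of models}

Fix a resolution $Y_0$ with reduced boundary $\Delta_0=\sum E_i$. For small $c>0$, the pair $(Y_0,\Delta_0-c\Div f)$ is klt. By \cite{BCHM} and the basepoint-free theorem, there is a finite minimal model program over the closure of $U$,
$$(Y_0,\Delta_0)\dashrightarrow\cdots\dashrightarrow(Y_t,\Delta_t),$$
with $\Q$-factorial dlt terms and $K_{Y_t}+\Delta_t$ semiample. It does not change $U$. On every term,
$$K_{Y_j}+\Delta_j\sim_\Q\cA:=\sum\alpha_iE_i .$$

Let $g_j$ be the extremal contraction of $Y_j$. A stratum of $Y_j$ is \emph{lost} if it lies in the exceptional locus of $g_j$. The strata of $Y_{j+1}$ are exactly the transforms of the others. For a stratum $W$ of $Y_0$, write $W_j\subset Y_j$ for its transforms and $j(W)$ for the last index at which it is a stratum. We say that $W$ \emph{survives} if $j(W)=t$.

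\begin{lemma}\label{lem:lost}
If a null stratum $W_j$ is lost, then $\dim g_j(W_j)<\dim W_j$.
\end{lemma}

\begin{proof}
Otherwise $W_j$ is minimal among the strata meeting the fiber of $g_j$ through its general point. Since $-(K_{Y_j}+\Delta_j)$ is $g_j$-ample, such a minimal stratum is unique \cite[Theorem~6.6]{Am}. So every $E_i$ meeting the fiber contains $W_j$, and $\cA=0$ near the fiber. But the fiber contains an $\cA$-negative curve.
\end{proof}

\subsection{Orbifold models}

Let $W$ be a null curve or surface, and write $\omega=\omega_W$.

\begin{defin}
An \emph{orbifold model} of $W$ is a dlt pair $(V,\Delta_V)$, birational to $W$ and projective over $X$, with coefficients $1$ or $1-1/d$, such that
$$\cA_V:=\Div\omega+\Delta_V\sim_\Q K_V+\Delta_V$$
is supported on the \emph{boundary} $\partial V=\lfloor\Delta_V\rfloor$. A prime divisor is \emph{ordinary} if it is not in $\Supp\Delta_V$. A \emph{corner} is a point on two boundary curves.
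\end{defin}

Thus every divisor of $V$ outside the boundary has defect $1/d\le1$.

\begin{lemma}\label{lem:adj}
The stratum $W_j$ with its different is an orbifold model. The pair $(Y_j,\Delta_j)$ is SNC at the generic point of each ordinary divisor of $W_j$.
\end{lemma}

\begin{proof}
By dlt adjunction \cite[\S4.2]{Ko}, the pair is dlt, its boundary consists of strata, and $\cA_{W_j}=\cA|_{W_j}$. Work at a general point of a divisor outside the boundary. Take the local abelian cover, \'etale in codimension one, on which all $E_i\supset W_j$ become Cartier. It is dlt, so the preimage of $W_j$ is normal, hence smooth at this point. This preimage is a complete intersection, so the cover is SNC. If $d$ is its degree, the different has coefficient $1-1/d$. Both claims follow.
\end{proof}

We recall the local structure of a surface $V$ as above (see \cite[Ch.~4]{KM}, \cite[\S3.3]{Ko}). It is the coarse space of a smooth orbifold with SNC boundary. Corners are SNC points of $(V,\Delta_V)$. At other boundary points the pair is a quotient of $(\C^2,\text{axis})$ by a finite diagonal group. Over such a point the minimal resolution $S_V\to V$ has a chain of curves, with $\Supp\Delta_V$ attached at its ends. Divisors centered outside $\partial V$ are positive. A null divisor centered at a point other than a corner lies over a negative curve. Finally, wherever $\Div\omega\le0$ on $V$, the same holds on $S_V$.

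Let $\cK^\bullet$ be the complex on $V$ of the contractions of $\omega$ with orbifold polyvector fields logarithmic along $\partial V$. In an orbifold chart it is $\gamma\,\Omega^\bullet(\log\partial V)$, where $\Div\gamma=\cA_V$. So it computes the extension of $L_W$ by zero across the positive part of $\partial V$ and by $Rj_*$ across the rest. On the orbifold, $\cK^0$ is the dual of the log canonical bundle.

On a surface, Verdier duality gives
\begin{equation}\label{eq:supp}
\HH^2_{\{w\}}(V,\cK^\bullet)=0\quad\text{unless $w$ is a corner of two positive curves.}
\end{equation}
Indeed, the opposite extension has a stalk in degree two only at such corners.

A \emph{dilation} is a vector field $\xi$ whose Lie derivative satisfies $\mathcal L_\xi\omega=\omega$. Suppose that $\omega$ has zero class in the hypercohomology of $\cK^\bullet$. Then the hypercohomology spectral sequence gives a logarithmic orbifold dilation, provided that $V$ is a curve or $H^1(\cK^0)=0$. This also works near a compact subset. Such a field lifts to $S_V$, because its local flow does.

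\begin{lemma}\label{lem:survive}
Let $W$ be a surviving null stratum of depth greater than $m$ and dimension at most two, and let $V=W_t$. Then the conclusions of Proposition~\ref{prop:exact} hold for $(V,\cK^\bullet)$ in place of $(W,P)$.
\end{lemma}

\begin{proof}
Choose a resolution over $Y_t$ on which the pullback $M$ of $\cA$ has disjoint positive and negative parts. We can do so without changing the open set where $(Y_t,\Delta_t)$ is SNC and these parts are already disjoint. Log canonicity gives $\alpha_i\ge\mu_i$, so Proposition~\ref{prop:exact} applies. The complexes $P$ and $\cK^\bullet$ agree outside a subset of codimension two in $V$, which contains no corner of two positive curves. Now use \eqref{eq:supp}.
\end{proof}

\subsection{Points and curves}

\begin{prop}\label{prop:curves}
If $m<n$, there are no null points. If $m<n-1$, every null curve $C$ is a vertical $\PP^1$ with
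$$\omega_C=x^{b}\,dx/x,\qquad b=b_C>0,$$
in a suitable coordinate. On $Y_{j(C)}$, its different is supported in $\{0,\infty\}$.
\end{prop}

\begin{proof}
A null point survives by Lemma~\ref{lem:lost}, contrary to Lemma~\ref{lem:survive}.

If $C$ is lost, it is vertical and $\deg\cA_C=\deg(K_C+\Delta_C)<0$. So $C=\PP^1$, its boundary is one negative point, and $\Delta_C$ has at most one more point. The claims follow.

If $C$ survives, Lemma~\ref{lem:survive} shows that it is vertical and has a dilation vanishing on $\Supp\Delta_C$. Hence
$$0\le\deg(K_C+\Delta_C)\le\deg(K_C+\lceil\Delta_C\rceil)\le0.$$
Thus either $C$ is elliptic with $\Delta_C=0$, or $C=\PP^1$ with $\Delta_C=0+\infty$. The dilation excludes the first case, and $b=0$ in the second.
\end{proof}

By \eqref{eq:expand} and \eqref{eq:ident}, such a curve contributes zero to the coefficient of $u^{1-n}$. This proves the first assertion of Theorem~\ref{thm:core}, and also the second when $m\ge n-2$.

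Until the end of Section~\ref{s:vanish}, assume that $m\le n-3$ and that one of (a)--(c) holds. We must show that the coefficient of $u^{2-n}$ is zero.

\section{The contribution of a surface}\label{s:coef}

Fix a null surface $W$. A \emph{good model} is a smooth model $S$, projective over $X$, such that at each point either $\Div\omega$ is SNC, or all divisors whose centers contain the point are positive. The surfaces $S_V$ are good, and so are blow-ups of good models. Put $S_j=S_{W_j}$.

A null divisor over $W$ is either a curve of $W_0$ or arises by blowing up a crossing with defects $b$ and $-b$, where a neutral branch may be absent. So each has the form given in Proposition~\ref{prop:curves}, and no two meet. If $b_C\ne1$, call the points of $C\setminus\{0,\infty\}$ \emph{free}. Put $j(C)=0$ if $C$ is not a curve of $W_0$; such a divisor is not a curve on any $W_j$.

If $\Div\omega=\sum(a_i-1)D_i$ is SNC on $S$, we follow \cite{Ve} and put
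$$
R(S)=\sum_{I:\ a_i\ne0\ \forall i\in I}[D_I^\circ\cap h^{-1}(\Pi)]\prod_{i\in I}\phi(a_i)
+\sum_{C\text{ null}}\theta(b_C)\,C^2 .
$$
The first sum includes $I=\varnothing$. Here and below, only null curves over $\Pi$ are counted.

Blowing up a free point of $C$ adds $\Lef-\theta(b_C)$ to $R$, and any other blow-up leaves $R$ unchanged. This is \cite[Lemma~1.5]{Ve}, whose proof is local at the blown-up point. In particular, $R$ extends to good models by resolving their non-SNC points.

For a good model $S$ and a null divisor $C$, blow up the center of $C$ repeatedly until $C$ appears. Let $y_S$ be a local equation of $C$ at a free point $p$ on the resulting surface. Define
$$c_p(S,S')=\ord_p\bigl((y_{S'}/y_S)|_C\bigr).$$
Then $c_p(S,S'')=c_p(S,S')+c_p(S',S'')$. For a morphism $S\to S'$, the number $c_p(S,S')$ counts the blow-ups centered at $p\in C$. Passing to a common resolution, we obtain
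\begin{equation}\label{eq:change}
R(S')=R(S)+\sum_C\bigl(\theta(b_C)-\Lef\bigr)\sum_{p\in C\text{ free}}c_p(S,S').
\end{equation}

\begin{prop}\label{prop:coef}
The coefficient of $u^{2-n}$ in $Z_\Pi$ is $\sum_WR^*(W)/N_W$, summed over the null surfaces of $Y_0$, where $N_W=\prod_{E_i\supset W}N_i$ and
$$R^*(W)=R(S_0)+\sum_C\bigl(\theta(b_C)-\Lef\bigr)\sum_{p\in C\text{ free}}c_p(S_0,S_{j(C)}).$$
\end{prop}

\begin{proof}
The strata lying on exactly $n-2$ null divisors give the first sum in $R(S_0)$. Let $C$ be a null curve over $\Pi$, cut out by the $E_i$ with $i\in I$. Let $(N_p,\alpha_p)$ be the data of the divisor transverse to $C$ at $p$, or $(0,1)$ if there is none. By \eqref{eq:expand}, the strata in $C$ contribute $-\sum_pN_p\theta(\alpha_p)/\prod_IN_i$. Since $\Div f\cdot C=0$, the numerator equals
$$\theta(b_C)\sum_{i\in I}N_i\,(E_i\cdot C)+\bigl(\theta(b_C)-\Lef\bigr)\sum_{p\text{ free}}N_p .$$

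Let $W^i\supset C$ be the null surface cut out by the divisors indexed by $I\setminus\{i\}$. Then $E_i\cdot C$ is the self-intersection of $C$ in $W^i$.

At a free point $p$, Proposition~\ref{prop:curves} and Lemma~\ref{lem:adj} show that $Y_{j(C)}$ is SNC and that $f$ is a unit times $\prod_I(y_i')^{N_i}$, where $y'_i$ is an equation of $E_i$. On $Y_0$ it is a unit times $z^{N_p}\prod_Iy_i^{N_i}$, where $z$ restricts to a coordinate on $C$. Therefore
$$N_p=\sum_{i\in I}N_i\ord_p\bigl((y'_i/y_i)|_C\bigr).$$
The $i$-th order on the right is $c_p(S_0,S_{j(C)})$ for the surface $W^i$. Assigning the terms with $N_i$ to $W^i$ gives the formula.
\end{proof}

\section{Attached lines and their periods}\label{s:lines}

\subsection{Attached lines}

An \emph{attached line} on a good model is a chain $T$ of neutral smooth rational curves with the following properties. It starts with a $(-1)$-curve $\Gamma$ and continues with a possibly empty chain $T'$ of $(-2)$-curves. It meets $\Div\omega$ only where $\Gamma$ crosses a null curve $C$ transversally at one free point $p$.

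\begin{lemma}\label{lem:branch}
Let $S\to S'$ be a morphism of good models with $c_p(S,S')\ne0$. Let $T\subset S$ be the total transform of the exceptional curve of the first blow-up at $p\in C$. If all $(-1)$-curves in $T$ have defect at most $1$, then $T$ is an attached line.
\end{lemma}

\begin{proof}
Blow-ups at $p\in C$ create neutral curves. A blow-up at any other point of these curves creates a curve of defect at least $2$, as do all blow-ups above it. One of the resulting curves would be a $(-1)$-curve on $S$. So all the blow-ups are at $p$.
\end{proof}

\begin{prop}\label{prop:lines}
Let $V$ be some $W_j$, or an orbifold model obtained from it by contracting curves and pushing forward $\Delta_{W_j}$.
\begin{enumerate}
\item No good model has an attached line over $\Pi$ with $b_C<1$ such that all curves meeting $T$, other than $C$ and the components of $T'$, are ordinary on $V$.
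\item Suppose that $h(V)$ is a point of $\Pi$ and $-(K_V+\Delta_V)$ is ample. Then either $\omega$ is exact on $V\setminus\Supp\Delta_V$ minus a finite set, or all defects are integers.
\end{enumerate}
\end{prop}

\begin{proof}
Suppose that one of the assertions fails. In either case, not all defects are integers. Resolve $Y_j$ without changing its SNC locus. In case (1), also blow up points until the transform $\widetilde W$ of $W_j$ dominates the good model. By Lemma~\ref{lem:adj}, $\widetilde W^\circ$ contains $V\setminus\Supp\Delta_V$ minus a finite set.

Let $Q\subset\widetilde W$ be the preimage of $(C\cup T)\setminus\{\infty\}$ in case (1), and let $Q=\widetilde W$ in case (2). Put
$$H=\HH^2(Q,Rj_*L_W).$$

\smallskip\noindent\emph{The class of $\omega$ in $H$ is nonzero.} In case (2) this is the assumption. In case (1), take a simple loop $\ell\subset C\setminus\{0,\infty\}$ around $0$, based at $p$ and avoiding the non-ordinary curves other than $C$. If the class vanished, $\omega$ would be exact on $\mathcal U\setminus(C\cup T')$ for a neighborhood $\mathcal U$ of $\ell\cup T$ in the good model. (Finite sets do not affect exactness.) Its class on $\mathcal U\setminus C$ would then be a combination of the components of $T'$. This class is orthogonal to those components, so it would vanish by negative definiteness.

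Now take a thin tube around $\ell$ whose two end circles lie in $\Gamma$. Close each end by the disc in $\Gamma$ complementary to a neighborhood of $p$. This gives a map from a sphere to $\mathcal U\setminus C$, with period
$$\pm2\pi i\int_\ell x^b\,\frac{dx}x=\pm2\pi i\,\frac{x(p)^b(e^{2\pi ib}-1)}b\ne0,$$
because $0<b<1$. So the class is nonzero.

Under (a) or (b), this contradicts Proposition~\ref{prop:exact} with $M=0$.

\smallskip\noindent\emph{Case \textup{(c)}.} We need two properties of $H$.

First, $H=F^1H$ for the Hodge filtration. To see this, pass to a resolved cyclic cover trivializing $L_W$. Apart from $\Q$, the weight graded pieces of $Rj_*\Q$ carry negative Tate twists. So it suffices that $\mathrm{Gr}_F^0H^2$ vanishes for the preimage of $Q$. In case (1) this preimage is a curve. In case (2) it is birational to a log del Pezzo surface, hence rational.

Second, for $v\in\cO(B)$ the class of $v\omega$ in $H$ is $v(0)[\omega]$. This is clear in case (2). In case (1), let $v(0)=0$, and blow up so that $Q$ and the boundary have normal crossings. As $Q$ meets no negative curve, $v\omega$ has positive defect along all its components. So its class lifts to the extension by zero across $Q$, and vanishes in $H$.

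Let $\mathcal P$ be the $*$-extension of $\cO_U\Omega$ to $B$. Taking the residue and restricting to $Q$ gives a morphism of mixed Hodge modules
$$\mathcal P\to i_{0*}H(2-n).$$
The image of $v\Omega$ has de Rham class $v(0)[\omega]$, so this morphism is nonzero. Its image is $i_{0*}H'$ with $0\ne H'=F^{n-1}H'$. Index the Hodge filtration of $\mathcal P$ from zero, so that $F_1$ corresponds to $F^{n-1}$. By strictness, some section of $F_1\mathcal P$ has nonzero class in $H$.

Write $c_a=\beta_a+l_a$ with $0<\beta_a\le1$ and integers $l_a\ge1$. In terms of the Hodge ideal $I_1$ of the divisor $\sum\beta_a\Div p_a$ \cite{MP1},
$$F_1\mathcal P=I_1\cdot\prod p_a^{l_a-1}\cdot\Omega .$$
Hence all $l_a=1$, and $I_1$ is trivial at $0$.

If $e\ge2$, subadditivity of Hodge ideals \cite[Theorem~15.1]{MP1} gives $I_1\subset(p_1,\,p_2\cdots p_e)$, which is impossible. If $e=1$, triviality of $I_1$ implies that the minimal exponent of $p_1$ at $0$ is at least $1+\beta_1$ \cite{MP2}. So $\lct_0(p_1)=1$, and (c) forces $c_1=2$. Then all defects are integers, a contradiction.
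\end{proof}

\subsection{Birational steps}

\begin{lemma}\label{lem:step}
Let $\pi:V\to\bar V$ be a birational morphism of orbifold models, of one of two kinds:
\begin{enumerate}
\item[$(-)$] $V$ is as in Proposition~\ref{prop:lines}, $-\cA_V$ is $\pi$-ample, and $\Delta_{\bar V}=\pi_*\Delta_V$;
\item[$(+)$] $\cA_V$ is $\pi$-ample, and $\partial V$ lies in the strict transform of $\partial\bar V$.
\end{enumerate}
Let $p$ be a free point of a null divisor $C$ over $\Pi$. Assume that on neither model is $C$ a curve with a corner at $p$. Then $c_p(S_V,S_{\bar V})=0$.
\end{lemma}

\begin{proof}
Suppose otherwise, and take $T$ as in Lemma~\ref{lem:branch} for $S_V\to S_{\bar V}$.

At the first blow-up at $p$, no boundary curve and no curve exceptional over $\bar V$ passes through $p$, except $C$. Indeed, if $C$ is a curve on $\bar V$, then its different vanishes at $p$, so $\bar V$ is smooth there. Otherwise, when $C$ first appears, it has at most two neighbors in the total transform of $\Delta_{\bar V}$, and they meet it at $0$ and $\infty$. So on $S_V$, among boundary and exceptional curves, only $C$ meets $T$ from outside.

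Next, $T$ contains no boundary curve of $V$. This is clear in case $(+)$. In case $(-)$, $\partial V$ is connected near each fiber of $\pi$ \cite[Theorem~5.48]{KM}, and near our fiber it contains a curve that is not contracted. A boundary curve in $T$ would therefore be joined to $C$ through a corner at $p$, which is excluded.

The $(-1)$-curves in $T$ are curves of $V$, since $S_V$ is minimal. They are not in the boundary, so have defect at most $1$. By Lemma~\ref{lem:branch}, $T$ is an attached line. The image of $\Gamma$ in $V$ is contracted by $\pi$ and meets $\partial V$ only at the image of $p$.

If $C$ were a curve on $V$, we would get $\cA_V\cdot\Gamma=0$, which is impossible. So $C$ is contracted to a singular point on a negative curve. Then $\cA_V\cdot\Gamma<0$, and we are in case $(-)$. Near that point $\Div\omega\le0$, so $b_C<1$. This contradicts Proposition~\ref{prop:lines}(1).
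\end{proof}

\begin{cor}\label{cor:last}
$R^*(W)=R(S_{j(W)})$.
\end{cor}

\begin{proof}
For $j<j(W)$, let $\bar V$ be the normalization of $g_j(W_j)$ in $\C(W)$, with the pushforward of $\Delta_{W_j}$. By the negativity lemma it is an orbifold model, and $W_j\to\bar V$ is an isomorphism over its corners. The morphisms $W_j\to\bar V\leftarrow W_{j+1}$ are of kinds $(-)$ and $(+)$.

For $j\ge j(C)$, Proposition~\ref{prop:curves} excludes corners at free points of $C$. Lemma~\ref{lem:step} gives $c_p(S_j,S_{j+1})=0$. Thus $c_p(S_0,S_{j(C)})=c_p(S_0,S_{j(W)})$, and \eqref{eq:change} applies.
\end{proof}

\section{Vanishing of the contributions}\label{s:vanish}

By Proposition~\ref{prop:coef} and Corollary~\ref{cor:last}, it remains to show that $R(S_V)=0$ for $V=W_{j(W)}$. We may assume that $h(W)$ meets $\Pi$.

\subsection{Rulings and dilations}

A \emph{simple ruling} is a fibration over a curve, with fibers contracted by $h$, whose general fiber is $\PP^1$ with induced form $x^bdx/x$, $b>0$. The points $x=\infty$ and $x=0$ trace sections $D$ and $D'$; we omit $D'$ if $b=1$.

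A \emph{standard model} is a $\PP^1$-bundle which is a simple ruling and has $D\cap D'=\varnothing$. It has $R=0$. Indeed, a null fiber has self-intersection zero, and all the other terms have the common factor $\Lef-1+\phi(b)+\phi(-b)$.

\begin{lemma}\label{lem:dil}
A good model $S$ has $R(S)=0$ in each of the following cases:
\begin{enumerate}
\item $S$ has a simple ruling, and a dilation near each fiber;
\item $S$ is vertical and has a global dilation.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Contract curves in fibers to reach a $\PP^1$-bundle. Then make elementary transformations at points of $D\cap D'$ to reach a standard model $S'$. The local dilations preserve $D$ and $D'$, so they vanish at these points and stay regular on $S'$. They also lift to the minimal resolution $S''$ of the indeterminacies of $S\dashrightarrow S'$.

Thus every blow-up in $S''\to S$ and $S''\to S'$ is centered at a zero of a dilation. On a null curve with $b_C\ne1$, a dilation restricts to $b_C^{-1}x\partial_x$, which vanishes at no free point. Hence $R(S)=R(S')=0$.

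(2) The connected automorphism group of $(S,\Div\omega)$ rescales a power of $\omega$ by a nontrivial character. So it contains a subgroup $\C^*$ on which this character is nontrivial. After blowing up fixed points, its orbit closures form a simple ruling. As in (1), these blow-ups preserve $R$, and (1) applies.
\end{proof}

\subsection{Surviving surfaces}

Let $V=W_t$. Then $\cA_V$ is semiample, and Lemma~\ref{lem:survive} applies.

Suppose first that $V$ has a simple ruling $\pi$ with two boundary sections. Near each fiber the orbifold line bundle $\cK^0$ is torsion. The cover trivializing it has quotient singularities and rational general fibers, so $R^1\pi_*\cK^0=0$. We get a dilation near each fiber, and $R(S_V)=0$.

If $V$ is not vertical, it has such a ruling. Indeed, the general fibers of $V\to h(V)$ are curves, and the last paragraph of the proof of Proposition~\ref{prop:curves} applies to their components.

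Let $V$ be vertical, and let $\pi:V\to\Sigma$ be the contraction defined by $\cA_V$.

\smallskip\noindent\emph{The case $\dim\Sigma=2$.} Kawamata--Viehweg vanishing gives $H^1(\cK^0)=0$. So there is a global dilation, and Lemma~\ref{lem:dil} applies.

\smallskip\noindent\emph{The case $\dim\Sigma=1$.} If $\cA_V$ meets the general fiber, then that fiber has two boundary points of opposite nonzero defects. This is the ruled case above. Otherwise $\cA_V=\pi^*\mathfrak d$ with $\deg\mathfrak d>0$. We show that this is impossible.

Pass to a cover on which $\omega$ is single-valued. Its general fibers carry nowhere vanishing logarithmic forms, so they are elliptic curves or twice punctured lines. After Stein factorization and base change we may assume that the family is semistable and that $\mathfrak d$ is integral. Add finitely many fibers to the boundary so that the family is log smooth. Pullback maps $\cK^\bullet$ to $\Omega^\bullet_{\log}(-\pi^*\mathfrak d)$, so $\omega$ has zero class in this complex.

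Let $\cH$ be the first relative logarithmic de Rham cohomology bundle. The exact sequence defining its Gauss--Manin connection gives a section $\eta$ of $\cH(-\mathfrak d)$ with
$$\nabla\eta=[\omega]\in F^1\cH\otimes\Omega^1_{\Sigma,\log}(-\mathfrak d),\qquad[\omega]\neq0.$$
If the fibers are rational or isotrivial elliptic, the graded pieces of $\cH$ are line bundles of degree zero, so $\eta=0$. Otherwise $\deg(\cH/F^1)<0$, so $\eta$ lies in $F^1$. The nonzero Kodaira--Spencer map kills it, so again $\eta=0$. This is a contradiction.

\smallskip\noindent\emph{The case $\dim\Sigma=0$.} Let $V'$ be the \'etale orbifold cover trivializing the log canonical bundle. If $\cA_V=0$, then $\omega$ is a nonzero logarithmic form on $V'$. It is nonexact by Deligne's degeneration theorem, a contradiction. So $\cA_V\ne0$, the boundary is nonempty, and $V'$ is birationally ruled.

If $H^1(\cO_{V'})=0$, then $H^1(\cK^0)=0$ and we get a global dilation. Otherwise the Albanese map rules $V'$ over a curve of positive genus, and this ruling descends to $V$. By adjunction, the boundary curves of $V'$ dominating the base meet no other boundary curves. So the boundary contains no whole fiber. As $\cA_V$ is nonzero and numerically trivial, it must meet the general fiber. This is again the ruled case.

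\subsection{Lost surfaces}

Let $j(W)<t$. By Lemma~\ref{lem:lost}, $V$ is covered by $\cA_V$-negative curves contracted by $h$. Run a minimal model program for $(V,\Delta_V)$ over $X$. It ends with a Mori fiber space. By Lemma~\ref{lem:step} it does not change $R(S_V)$, since no null curve has a corner at a free point. So assume that $V\to\Sigma$ is a Mori fiber space.

\smallskip\noindent\emph{The base is a curve.} The general fiber has one negative boundary point and at most one orbifold point. So the ruling is simple, with $b\le1$. Let $S$ be the blow-up of $S_V$ at the transversal crossings of $D$ and $D'$; then $R(S)=R(S_V)$. In each fiber of $S$, contract all components except the one meeting $D$. This gives a standard model $S'$.

We claim that $c_p(S,S')=0$ for all free points over $\Pi$, so that $R(S)=0$. Otherwise take $C$ and $T$ as in Lemma~\ref{lem:branch}. They lie over a fiber $F$ of $V$, which is irreducible. The curve $C$ meets the other components of the fiber and of $D\cup D'$ in at least three points, namely $0$, $\infty$ and $p$.

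Suppose that $F\subset\partial V$. If $C\ne F$, then $C$ lies in a chain and has at most two neighbors. If $C=F$, then its different has at most two points, as in Proposition~\ref{prop:curves}. Both are contradictions.

So $F\not\subset\partial V$. Then $\Div\omega\le0$ near the fiber, and $b_C<1$. The only possible $(-1)$-curve in $T$ is $F$, so $T$ is an attached line with $\Gamma=F$. Among the remaining fiber components and $D,D'$, it meets only $C$. This contradicts Proposition~\ref{prop:lines}(1).

\smallskip\noindent\emph{The base is a point.} Now $V$ is a log del Pezzo surface of Picard number one. Any two boundary curves meet, and by adjunction each carries at most one corner. Since $-\cA_V$ is ample, there is a negative one. So there are one or two boundary curves.

If there are two, suitable multiples of them span a pencil. A weighted blow-up of the corner resolves it, and we add the exceptional curve to the boundary. This is crepant and does not change $R$. We obtain a Mori fiber space over a curve, with two corners that may be toric singular points. They are resolved by chains, so the preceding argument applies unchanged.

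If there is one, use Proposition~\ref{prop:lines}(2). In its first alternative, $\omega$ has zero class in $\HH^2(V,\cK^\bullet)$ by \eqref{eq:supp}. Kawamata--Viehweg vanishing gives $H^1(\cK^0)=0$, and Lemma~\ref{lem:dil}(2) applies.

In the second alternative, $-\Div\omega$ is an effective integral divisor on the rational surface $S_V$. To extract a null divisor one blows up only points on negative curves, which keeps this divisor effective. So every null divisor has $b_C=1$, and $R$ does not depend on the model. It suffices to find one standard model.

Choose a $\PP^1$-fibration, first blowing up a point of $\Div\omega$ if $S_V=\PP^2$. The polar divisor has degree two on a fiber, which leaves three cases.

-- If its horizontal part is a double section, contraction gives a standard model.

-- If it is two sections, they are null with residues $\pm dx$, and $\omega=dx\wedge dy/y$ in suitable birational coordinates.

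-- If it is a bisection, its residue $dx$ is odd under the covering involution. So we may take the base coordinate $z=x^2$, and a fiber coordinate $w$ with $\omega=c\,dz\wedge dw/(w^2-z)$ for a constant $c$. With $y=w^2-z$ this becomes $c\,dw\wedge dy/y$.

In the last two cases, $\PP^1\times\PP^1$ with the projection $y$ is a standard model. This completes the proof of Theorem~\ref{thm:core}.\qed

\section{From volume forms to Bernstein--Sato ideals}\label{s:ideals}

\begin{proof}[Proof of the Main theorem]
We may assume that the hyperplane is $\nu_i+\sum_jN_{ij}s_j=0$ for some $i$. It meets the diagonal at a point $-(q_0,\ldots,q_0)$ with $q_0>0$. Let $-q$ be any rational point of the hyperplane, close to this one, such that $b(-q_1+\eps,\ldots,-q_r+\eps)$ has order exactly $m$ in $\eps$. These are all the rational points of a nonempty open subset of the real hyperplane. So it suffices to bound the order at $-q$.

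Replace $\A^n$ by a small affine neighborhood $B$ of $0$. The resolution $\rho$ maps to $B\times\prod_j\PP^{k_j}$ by the generators of the ideals. Partition $\{0\}\times\prod\PP^{k_j}$ into locally closed sets $\Pi$, each inside a standard chart $X=B\times\A^{\sum k_j}$.

Suppose that $f_{j0}$ generates $\fa_j$ over this chart. Put
$$f=\prod_jf_{j0},\qquad\Omega=dx\Big/\prod_jf_{j0}^{q_j},$$
and embed $U=B\setminus f^{-1}(0)$ in $X$ by the ratios $f_{jl}/f_{j0}$. The preimage of $X$ is a resolution in the sense of Section~\ref{s:setting}. The expansion of $Z$ at $-q$ is the sum of the corresponding series $Z_\Pi$.

We check \eqref{eq:Bm}. Transpose \eqref{eq:BS} to right modules, invert the $t_{j0}$, and use the coordinates $t_{j0}$ and $t_{jl}/t_{j0}$. Then $s_j$ becomes $t_{j0}\partial_{t_{j0}}$. The ring $\mathcal V$ maps into the ring generated by $\mathcal D_X$, the $t_{j0}$ and the $s_j$, and $\mathfrak t_j$ becomes $(t_{j0})$. The section $\delta$ becomes $\prod f_{j0}^{s_j}dx$, on which $t_{j0}$ acts by $s_j\mapsto s_j+1$. Hence
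$$b(s)\prod f_{j0}^{s_j}\,dx\in\prod f_{j0}^{s_j+1}dx\cdot\mathcal D_X[s_1,\ldots,s_r].$$
Substituting $s_j=-q_j+\eps$ gives \eqref{eq:Bm}.

If $q_0<1+\lct_0(\prod\fa_j)$, then $\nu_i-\sum_j(q_j-1)N_{ij}>0$ for all $i$. This is case (b) of Theorem~\ref{thm:core}.

Otherwise all $q_j>1$. Write $f$ as a unit times $\prod p_a^{e_a}$. The exponents of $\Omega$ satisfy $c_a>e_a\ge1$. Suppose that there is a single factor. If $e_1\ge2$, then $c_1>2\ge1+\lct_0(p_1)$. If $e_1=1$, then $r=1$ and
$$c_1=q_0\ge1+\lct_0(\fa_1)\ge1+\lct_0(p_1).$$
So we are in case (c). Theorem~\ref{thm:core} now gives the required bound.
\end{proof}

Theorem~\ref{mainth} follows, since $n-2\le k\le\max(m,n-3)$ implies $k\le m$.

\begin{proof}[Proof of Corollary~\ref{cor:linear}]
We may assume that $d\ge2$, and that $\fa=(f_l)$ vanishes at $0$, as otherwise $G$ is smooth. The product of a log resolution of $\fa$ with the $y$-space is a log resolution of $G$. It has one additional component, with data $(1,1)$, which contains $\{y=0\}$. Hence
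$$Z_G=Z_\fa\cdot\frac{\Lef-1}{\Lef T^{-1}-1}.$$
Musta\c t\u a's theorem \cite{Mu} gives $b_G=(s+1)b_\fa$ over every neighborhood of $x=0$. By homogeneity in $y$, it follows that $b_{G,0}=(s+1)b_{\fa,0}$. Apply Theorem~\ref{mainth} to $\fa$.
\end{proof}

\begin{thebibliography}{BCHM}

\bibitem[Am]{Am} F. Ambro, \emph{Quasi-log varieties}, Proc. Steklov Inst. Math. 240 (2003).
\bibitem[BV]{BV} D. Bath, W. Veys, \emph{The strong monodromy conjecture for a class of homogeneous polynomials in three variables}, arXiv:2602.20922.
\bibitem[Be]{Be} A. Beilinson, \emph{How to glue perverse sheaves}, Lecture Notes in Math. 1289 (1987).
\bibitem[BBD]{BBD} A. Beilinson, J. Bernstein, P. Deligne, \emph{Faisceaux pervers}, Ast\'erisque 100 (1982).
\bibitem[BCHM]{BCHM} C. Birkar, P. Cascini, C. Hacon, J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).
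\bibitem[Bu]{Bu} N. Budur, \emph{Bernstein--Sato ideals and local systems}, Ann. Inst. Fourier 65 (2015).
\bibitem[BMS]{BMS} N. Budur, M. Musta\c t\u a, M. Saito, \emph{Bernstein--Sato polynomials of arbitrary varieties}, Compos. Math. 142 (2006).
\bibitem[BSZ]{BSZ} N. Budur, Q. Shi, H. Zuo, \emph{The monodromy conjecture for remarkable poles}, arXiv:2611.30999.
\bibitem[DY]{DY} D. Davis, R. Yang, \emph{Multivariate V-filtrations and the strong monodromy conjecture for hyperplane arrangements}, arXiv:2605.25314.
\bibitem[DL]{DL} J. Denef, F. Loeser, \emph{Motivic Igusa zeta functions}, J. Algebraic Geom. 7 (1998).
\bibitem[EV]{EV} H. Esnault, E. Viehweg, \emph{Logarithmic de Rham complexes and vanishing theorems}, Invent. Math. 86 (1986).
\bibitem[Es]{Es} A. Esterov, \emph{The monodromy conjecture for high-order poles, and norms of residue antiderivatives}, arXiv:2610.22111.
\bibitem[HMY]{HMY} J. Howald, M. Musta\c t\u a, C. Yuen, \emph{On Igusa zeta functions of monomial ideals}, Proc. Amer. Math. Soc. 135 (2007).
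\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Singularities of the minimal model program}, Cambridge Univ. Press, 2013.
\bibitem[KM]{KM} J. Koll\'ar, S. Mori, \emph{Birational geometry of algebraic varieties}, Cambridge Univ. Press, 1998.
\bibitem[Lo]{Lo} F. Loeser, \emph{Fonctions d'Igusa $p$-adiques et polyn\^omes de Bernstein}, Amer. J. Math. 110 (1988).
\bibitem[MTV]{MTV} A. Melle-Hern\'andez, T. Torrelli, W. Veys, \emph{On `maximal' poles of zeta functions, roots of $b$-functions and monodromy Jordan blocks}, J. Topol. 2 (2009).
\bibitem[Mu]{Mu} M. Musta\c t\u a, \emph{Bernstein--Sato polynomials for general ideals vs.\ principal ideals}, Proc. Amer. Math. Soc. 150 (2022).
\bibitem[MP1]{MP1} M. Musta\c t\u a, M. Popa, \emph{Hodge ideals for $\Q$-divisors: birational approach}, J. \'Ec. polytech. Math. 6 (2019).
\bibitem[MP2]{MP2} M. Musta\c t\u a, M. Popa, \emph{Hodge ideals for $\Q$-divisors, $V$-filtration, and minimal exponent}, Forum Math. Sigma 8 (2020).
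\bibitem[NX]{NX} J. Nicaise, C. Xu, \emph{Poles of maximal order of motivic zeta functions}, Duke Math. J. 165 (2016).
\bibitem[RV]{RV} B. Rodrigues, W. Veys, \emph{Poles of zeta functions on normal surfaces}, Proc. London Math. Soc. 87 (2003).
\bibitem[Sa1]{Sa1} M. Saito, \emph{Mixed Hodge modules}, Publ. RIMS 26 (1990).
\bibitem[Sa2]{Sa2} M. Saito, \emph{Multiplier ideals, $b$-function, and spectrum of a hypersurface singularity}, Compos. Math. 143 (2007).
\bibitem[Ta]{Ta} S. Tan, \emph{The multivariable strong monodromy conjecture for plane curves}, arXiv:2608.26087.
\bibitem[VV]{VV} L. Van Proeyen, W. Veys, \emph{The monodromy conjecture for zeta functions associated to ideals in dimension two}, Ann. Inst. Fourier 60 (2010).
\bibitem[Ve]{Ve} W. Veys, \emph{Vanishing of principal value integrals on surfaces}, J. Reine Angew. Math. 598 (2006).

\end{thebibliography}

\end{document}
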